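\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}\newcommand{\q}{\mathfrak q}\newcommand{\ff}{\mathbf f}
\newcommand{\sr}{\mathrm{sr}}\newcommand{\st}{\mathrm{st}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sA}{\mathscr A}\newcommand{\sB}{\mathscr B}\newcommand{\sF}{\mathscr F}

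\begin{document}
\title{Non-invariant endoscopic transfer: geometric and spectral analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lu proved that geometric and spectral non-invariant transfer coincide for the inner forms of a $p$-adic general linear group. We prove this for the endoscopy of every connected reductive group over every local field of characteristic zero, and we stabilize the invariant weighted characters of tempered representations, a problem posed by Arthur. We also characterize the weighted orbital integrals of compactly supported functions on any such group, and deduce that non-invariant transfers always exist. In particular, the transfer from $\mathfrak{gl}_m(\mathbb H)$ to $\mathfrak{gl}_{2m}(\R)$ exists in the Schwartz space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}
A non-invariant transfer is a correspondence of test functions that respects weighted distributions. The notion is due to Labesse \cite{La} and was developed by Chaudouard \cite{Ch}, both in the setting of base change. It can be expressed with weighted orbital integrals (geometric transfer) or with weighted characters (spectral transfer). For the inner forms of $\GL_n$ over a $p$-adic field, geometric transfers exist (\cite{Ch}; see \cite[Theorem 4.4]{Lu1}), and Lu \cite{Lu2} proved that the two notions agree. Lu presents this as evidence for a conjecture of Arthur on general $p$-adic groups. We treat here all connected reductive groups over all local fields of characteristic $0$.

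\subsection{Main results}
Let $F$ be a local field of characteristic $0$ and $G$ a connected reductive group over $F$. A Levi subgroup $M$ and a Schwartz function $f$ on $G(F)$ give weighted orbital integrals $J_M(f):\gamma\mapsto J_M^G(\gamma,f)$ and canonically normalized weighted characters $\phi_M(f):\pi\mapsto J_M^G(\pi,f)$, with $\pi$ tempered. An elliptic endoscopic datum $M'$ of $M$ gives a transfer map $u\mapsto u^{M'}$, a finite set $\cE_{M'}(G)$ of elliptic endoscopic data of $G$, and Arthur's coefficients $\iota_{M'}(G,G')$. These objects are recalled in Section \ref{sec:prelim}.

For $f$ of compact strongly regular support, Arthur \cite{A94} attached to the weighted characters invariant distributions $I_M^G(\pi,f)$. Our first result stabilizes them.

\begin{theorem}[Theorem \ref{thm:arthur}]\label{A}
There are stable distributions $S_R^H(\varphi,\cdot)$, attached to the quasi-split groups $H$, their Levi subgroups $R$ and the stable tempered virtual characters $\varphi$ of $R(F)$, with the following property. For all $G$, $M$, $M'$, and every stable tempered virtual character $\varphi'$ of $M'$, with transfer $\tau$ to $M$,
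\[I_M^G(\tau,f)=\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')\,S_{M'}^{G'}(\varphi',f^{G'}).\]
\end{theorem}

For $p$-adic $F$, this comparison is the subject of Conjecture 10.1 in the original manuscript of \cite{A96}. We know that conjecture through the account in \cite{Lu2}. The precise formulation above is ours, modelled on \cite[\S3]{A99}.

To compare the non-invariant distributions themselves, one needs functions on the endoscopic groups of $G$, on their endoscopic groups, and so on. We call such a finite collection a \emph{system}. A system is \emph{geometric} if its weighted orbital integrals satisfy identities of the above shape, and \emph{spectral} if its weighted characters do (Definition \ref{def:system}). For a non-split inner form of $\GL_n$, a system is a pair $(f,f^*)$.

\begin{theorem}[Theorems \ref{thm:equiv}, \ref{thm:exist}]\label{B}~
\begin{enumerate}
\item A system of Schwartz functions is geometric if and only if it is spectral.
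\item Every $f\in C_c^\infty(G(F))$ extends to a geometric and spectral system of compactly supported functions.
\end{enumerate}
\end{theorem}

The second point rests on a non-invariant trace Paley--Wiener theorem. Let $\cI(M)$ be the space of orbital integrals of Schwartz functions on $M(F)$, and let $I_M^L$ denote Arthur's invariant weighted orbital integrals.

\begin{theorem}[Theorem \ref{thm:PW}]\label{C}
A Weyl-invariant family of elements $h_M\in\cI(M)$ is of the form $(\phi_M(f))_M$ with $f\in C_c^\infty(G(F))$ if and only if $\sum_{L\supseteq M}I_M^L(h_L)$ has bounded support for every $M$.
\end{theorem}

Theorem \ref{thm:PW} is more precise: it allows one to prescribe at once the integrals $J_L^Q$ for all parabolic subgroups $Q$. This is needed in the setting of \cite{Lu1,Lu2}, where we remove the restriction to $p$-adic fields.

\begin{theorem}[Theorem \ref{thm:GL}]\label{D}
Let $\g$ be a central simple algebra of degree $n$ over $F$, and $\g^*=\mathfrak{gl}_n$. Geometric and spectral transfer of Schwartz--Bruhat functions, in the sense of \cite{Lu2}, coincide. Every $f\in\mathcal S(\g(F))$ has a transfer in $\mathcal S(\g^*(F))$.
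\end{theorem}

Theorems \ref{A} and \ref{B}(1) are obtained by a short inversion argument from a deep result, Arthur's stabilization of the $I_M^L$ (Theorem \ref{thm:stab}). Thus, unlike \cite{Lu2}, we do not avoid the invariant trace formula. For $p$-adic $F$ that result uses the weighted fundamental lemma, proved for split groups by Chaudouard and Laumon \cite{CL} and in general in the recent preprint of Halleck-Dub\'e \cite{HD}. Theorems \ref{C} and \ref{D}, and the archimedean case of Theorems \ref{A} and \ref{B}, do not depend on that lemma.

Most of our work goes into Theorem \ref{C}. Its closest predecessors are the constructions of test functions in \cite{La,Ch}. For $p$-adic $F$ we combine a linear independence property of the weights with the Bernstein centre. For archimedean $F$ we construct differential operators that act on the weights by multiplication, and use the simplicity of a ring of invariant differential operators in the manner of Wallach and of Levasseur--Stafford \cite{LS}.

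We do not treat positive characteristic or twisted endoscopy. Theorem \ref{B} involves only the weights with $Q=G$. It applies to each constant term $f_Q$, but outside Theorem \ref{D} we assert no compatibility between the systems so obtained.

\subsection{Plan of the article}
Section \ref{sec:prelim} fixes the notation and states the results that we quote. Section \ref{sec:identities} proves the transfer identities, and Section \ref{sec:PW} the Paley--Wiener theorem. Section \ref{sec:exist} deduces the existence of transfers. Section \ref{sec:GL} returns to the inner forms of $\GL_n$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and normalization of measures}
Complex groups are regarded as real groups by restriction of scalars. We fix a minimal Levi subgroup $M_0$ of $G$, a maximal compact subgroup $K$ in good position (special if $F$ is $p$-adic), and representatives $\dot w\in K$ of the Weyl group $W_0^G$. We use Arthur's notation $\cL^G(M)$, $\cP(M)$, $\cF(M)$, $M_Q$, $N_Q$, $a_M^Q$, $H_P$, and put $\cL=\cL(M_0)$ and $\deg M=\dim a_M^G$. The strongly regular semisimple locus is $G_\sr$.

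Haar measures on reductive groups, tori included, are chosen so as to be preserved by $F$-isomorphisms. The measures on the spaces $a_M^L$ come from a Weyl- and Galois-invariant scalar product on the cocharacters of $G$. Levi subgroups and endoscopic groups inherit it.

Let $\mathcal C(G)$ be the Harish-Chandra Schwartz space. Write $f_G$ for the orbital integrals of $f$ on $G_\sr(F)$, normalized by $|D^G|^{1/2}$. The spaces $C_c^\infty(G_\sr(F))$, $C_c^\infty(G(F))$ and $\mathcal C(G)$ have images
\[\cI_\sr(G)\subseteq\cI_c(G)\subseteq\cI(G)\]
under $f\mapsto f_G$. For quasi-split $G$, stable orbital integrals give spaces $S\cI_\sr(G)\subseteq S\cI_c(G)\subseteq S\cI(G)$. An element of $\cI(G)$ can also be viewed as a function on tempered characters, and is determined by that function. The same holds for $S\cI(G)$ and stable tempered virtual characters \cite{A94b,A96,Sh}.

A class function on $M(F)\cap G_\sr$ has \emph{bounded support} if the image of its support in $(M/\!/M)(F)$ is relatively compact. The following fact is standard.

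\begin{lemma}\label{lem:bounded}
An element of $\cI(G)$ (resp.\ $S\cI(G)$) with bounded support lies in $\cI_c(G)$ (resp.\ $S\cI_c(G)$).
\end{lemma}
\begin{proof}
Over $\R$, orbital integrals of Schwartz functions satisfy the smoothness and jump conditions of Harish-Chandra and Shelstad. Together with bounded support, these characterize $\cI_c(G)$ and $S\cI_c(G)$ \cite{Bo}.

Let $F$ be $p$-adic, let $f\in\mathcal C(G)$ be bi-invariant under a compact open subgroup $K_1$, and let $\omega$ be the preimage of a compact open subset of $(G/\!/G)(F)$. By Howe's conjecture \cite{Cl}, the functions $g_G|_\omega$, for $g$ compactly supported and bi-$K_1$-invariant, form a finite-dimensional space. As $f$ is a limit of such $g$, we have $1_\omega f_G=(1_\omega g)_G$ for one of them. Both assertions follow.
\end{proof}

\subsection{\texorpdfstring{$(G,M)$}{(G,M)}-families}\label{subsec:GM}
A $(G,M)$-family $c$ gives numbers $c_L^Q$ for $L\in\cL(M)$ and $Q\in\cF(L)$. We call $(L,Q)$ a \emph{couple}, of degree $\dim a_L^Q$. The number $c_L^Q$ depends only on the part of that degree in the Taylor series of $c$ along $(a_M^G)^*$.

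The chambers of the elements of $\cF(M)$ form a simplicial fan in $(a_M^G)^*$. Let $\cR_M$ be the graded ring of continuous, piecewise polynomial, complex functions on this fan. Its elements are the polynomial $(G,M)$-families. The rays are spanned by the vectors $\varpi_Q=2\rho_Q$ with $Q$ maximal proper. Let $x_Q$ be the piecewise linear function with $x_Q(\varpi_{Q'})=\delta_{Q,Q'}$. The $x_Q$ generate $\cR_M$ \cite{Bi}.

The common kernel of the forms $c\mapsto c_L^Q$ is a graded ideal, by the product formula
\[(cd)_L^Q=\sum_{L_1,L_2}d_L^{M_Q}(L_1,L_2)\,c_L^{Q_1}d_L^{Q_2}\]
of \cite[\S7]{A88}. It contains the linear functions. Let $\cH_M=\bigoplus_k\cH_M^k$ be the quotient. It is a finite-dimensional graded ring, on which the $c_L^Q$ serve as (redundant) coordinates.

Let $v(x)\in\cH_M$ be the class of Arthur's family $v_P(\lambda,x)=e^{-\lambda(H_P(x))}$. Thus
\[v(x)=\exp\Bigl(-\sum_Q\varpi_Q(H_Q(x))\,x_Q\Bigr).\]
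The normalizer of $M$ in $G(F)$ acts on $\cH_M$, with $M(F)$ acting trivially, and $v(nx)=n\cdot v(x)$.

\subsection{Reminder on weighted orbital integrals and weighted characters}
For $f\in\mathcal C(G)$ and $\gamma\in M(F)\cap G_\sr$, put
\[\mathbf J_M(\gamma,f)=|D^G(\gamma)|^{1/2}\int_{G_\gamma(F)\backslash G(F)}f(x^{-1}\gamma x)\,v(x)\,dx\in\cH_M.\]
Its coordinates are the weighted orbital integrals $J_L^Q(\gamma,f)=J_L^{M_Q}(\gamma,f_Q)$, and its part of degree $0$ is $f_G(\gamma)$. We write $J_L^Q(f)$ for the resulting class function on $L(F)\cap G_\sr$.

The weighted character $J_L^Q(\pi,f)=J_L^{M_Q}(\pi,f_Q)$, normalized as in \cite{A98}, is a linear function of the operator by which $f$ acts on the representation induced from $\pi$. We quote the following from \cite{A94} and \cite[\S3]{A98}.

\begin{theorem}[Arthur]
The function $\pi\mapsto J_L^Q(\pi,f)$ on tempered representations is an element $\phi_L^Q(f)$ of $\cI(L)$. There are linear maps $I_M^L$ from $\cI(L)$ to class functions on $M(F)\cap L_\sr$, independent of $K$ and compatible with isomorphisms, such that $I_M^M=\mathrm{id}$ and
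\begin{equation}\label{eq:tri}
J_M^Q(f)=\sum_{L\in\cL^{M_Q}(M)}I_M^L\,\phi_L^Q(f).
\end{equation}
\end{theorem}

We omit $Q$ when $Q=G$. A \emph{family} on $G$ is a $W_0^G$-invariant collection $(u_M)_{M\in\cL}$ of class functions on the sets $M(F)\cap G_\sr$. It extends by conjugation to all Levi subgroups. For a family $k$ with $k_M\in\cI(M)$, put
\[(\mathbf Ik)_M=\sum_{L\in\cL(M)}I_M^Lk_L.\]
The operator $\mathbf I$ is unitriangular, hence injective, and $J(f)=\mathbf I\phi(f)$.

\subsection{Reminder on endoscopy}\label{subsec:endo}
We follow \cite{A99} and \cite[Chapter I]{MW}. All endoscopic data are assumed relevant. A datum $G'$ comes with an auxiliary extension by a central induced torus and a unitary character of that torus. A function on $G'$ means an equivariant function on the extension, and supports are taken modulo the torus. For the sake of induction $G$ may carry such central data too, except in Section \ref{sec:PW}. Lemma \ref{lem:bounded} extends to this case by cutting off along the torus.

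Fix a set $\cE(G)$ of representatives for the isomorphism classes of elliptic data. It is finite, and contains $G$ itself when $G$ is quasi-split. The data other than $G$ itself are called \emph{lower}. They are quasi-split, and either have smaller derived group or are the quasi-split form of a non-quasi-split $G$. ``Induction on $G$'' means that the assertion is assumed for the lower data.

For a class function $u$ on $G_\sr(F)$ put $u^{G'}(\delta)=\sum_\gamma\Delta(\delta,\gamma)u(\gamma)$. This map preserves bounded support and sends $\cI_\sr(G)$ to $S\cI_\sr(G')$. By the transfer theorem and its spectral form \cite{A96,Sh}, it also sends $\cI(G)$ continuously to $S\cI(G')$.

A \emph{pair} $(M,M')$ consists of $M\in\cL$ and an elliptic datum $M'=(M',\mathcal M',s_M)$ of $M$, where $\mathcal M'\subseteq{}^LM\subseteq{}^LG$ and $s_M$ centralizes $\mathcal M'$. Each $s\in s_MZ(\widehat M)^\Gamma/Z(\widehat G)^\Gamma$ defines a datum $G'(s)$ of $G$ with dual group $Z_{\widehat G}(s)^0$, having $M'$ as a Levi subgroup. Let $\cE_{M'}(G)$ be the finite set of those that are elliptic, and put
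\[\iota_{M'}(G,G')=|Z(\widehat M')^\Gamma/Z(\widehat M)^\Gamma|\cdot|Z(\widehat G')^\Gamma/Z(\widehat G)^\Gamma|^{-1}.\]
The pair is \emph{principal} if $G$ is quasi-split and $M'=M$. This holds exactly when $G$ itself lies in $\cE_{M'}(G)$, and its coefficient is then $1$. If $(M,M')$ is not principal, neither is any $(L,L')$ with $L\in\cL(M)$ and $L'\in\cE_{M'}(L)$.

\begin{theorem}[Arthur]\label{thm:stab}
For quasi-split $H$ and its Levi subgroups $R$, there are linear maps $S_R^H$ from $S\cI(H)$ to stable class functions on $R(F)\cap H_\sr$, compatible with isomorphisms and with $S_H^H=\mathrm{id}$, such that for every $G$, every pair $(M,M')$ and every $h\in\cI(G)$,
\[(I_M^Gh)^{M'}=\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')\,S_{M'}^{G'}(h^{G'})\]
on the strongly $G$-regular elements of $M'$.
\end{theorem}

This is the conjecture of \cite[\S3]{A99}. It is proved in \cite{A03} (see also \cite{MW}), given the weighted fundamental lemma \cite{CL,HD}, and by local means over $\R$ in \cite{A08}. Over $\R$ it is stated for $K$-groups; we apply it to functions supported on one component. The statement for compactly supported functions gives the one for $\cI(G)$ by continuity. Indeed the distributions are tempered, and by the spectral descriptions cited above the compactly supported elements are dense in $\cI(G)$ and in the kernel of $\cI(H)\to S\cI(H)$.

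For a family $k$ on $H$ with $k_R\in S\cI(R)$, put $(\mathbf Sk)_R=\sum_{L\in\cL^H(R)}S_R^Lk_L$. Again $\mathbf S$ is unitriangular.

An isomorphism of data transports stable families, so as to preserve transfer factors \cite[I.2.5--2.6]{MW}. Up to inner automorphisms, which act trivially, there are finitely many isomorphisms between two data. Suppose given a stable family $u[G']$ for each $G'\in\cE(G)$. \emph{In any sum over $\cE_{M'}(G)$, the symbol $u[G']$ means the average of the transports to $G'$ of the family attached to its representative.} This averaging commutes with $\mathbf S$. If $u$ is a family on $G$, define the \emph{defect} at $(M,M')$ by
\[d_{M'}(u,u[\cdot])=(u_M)^{M'}-\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')\,u[G']_{M'}.\]
Defects are compatible with isomorphisms of pairs, that is, those induced by conjugation in $G(F)$ and $\widehat G$. Moreover, an isomorphism from $G'\in\cE_{M'}(G)$ to $G_1'\in\cE_{M_1'}(G)$ that carries $M'$ to $M_1'$ induces an isomorphism of pairs \cite[I.3.2--3.4]{MW}.

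\section{Non-invariant transfer identities}\label{sec:identities}

\subsection{A supplementary lemma}
The rearrangement below is a standard step in Arthur's stabilization.

\begin{lemma}\label{lem:key}
Let $k$ be a family on $G$ with values in the spaces $\cI(M)$. For $G'\in\cE(G)$, let $k[G']$ be a family on $G'$ with values in the spaces $S\cI(R)$. Then at every pair
\begin{equation}\label{eq:key}
d_{M'}(\mathbf Ik,\mathbf Sk[\cdot])=\sum_{L\in\cL(M)}\ \sum_{L'\in\cE_{M'}(L)}\iota_{M'}(L,L')\,S_{M'}^{L'}\,d_{L'}(k,k[\cdot]).
\end{equation}
The term $L=M$ on the right is $d_{M'}(k,k[\cdot])$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:stab}, the terms $(k_L)^{L'}$ on the right add up to $((\mathbf Ik)_M)^{M'}$. It remains to show that
\[\sum_L\sum_{L'\in\cE_{M'}(L)}\sum_{G'\in\cE_{L'}(G)}\iota_{M'}(L,L')\iota_{L'}(G,G')\,S_{M'}^{L'}k[G']_{L'}
=\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')(\mathbf Sk[G'])_{M'}.\]
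The product of the two coefficients is $\iota_{M'}(G,G')$. The triples $(L,L',G')$ correspond to the choices of $s\in s_MZ(\widehat M)^\Gamma/Z(\widehat G)^\Gamma$ and $L$ such that $G'(s)$ and $L'(s)$ are elliptic. Fix $s$ and identify $a_M$ with $a_{M'}$. Then $L'(s)$ is the centralizer of $a_L$ in $G'(s)$, and is elliptic exactly when $a_{L'(s)}=a_L$. Every root hyperplane of $(G'(s),M')$ is one of $(G,M)$. Hence each $L'\in\cL^{G'(s)}(M')$ satisfies $a_{L'}=a_L$ for exactly one $L$, and the two sums agree.
\end{proof}

\subsection{Invariant weighted characters}
If $f\in C_c^\infty(G_\sr(F))$, then $J_L(f)\in\cI_\sr(L)$. Following \cite{A94}, one exchanges the roles of the two sides of \eqref{eq:tri}, and defines $\Theta_M^G:\cI_\sr(G)\to\cI(M)$ inductively by
\[\phi_M(f)=\sum_{L\in\cL(M)}\Theta_M^L\,J_L(f).\]
The invariant weighted character $I_M^G(\pi,f)$ is the value of $\Theta_M^G(f_G)$ at $\pi$. Substitute this formula in \eqref{eq:tri} and use induction on the Levi subgroup. With $h=f_G$, this gives
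\begin{equation}\label{eq:inv}
\Theta_G^G(h)=h,\qquad(\mathbf I\Theta^G(h))_M=0\quad(M\neq G).
\end{equation}
These equations determine the family $\Theta^G(h)$. In particular it does depend only on $h$.

\begin{theorem}\label{thm:arthur}
For quasi-split $H$ and its Levi subgroups $R$, there are unique linear maps $\Theta_R^{H,\st}:S\cI_\sr(H)\to S\cI(R)$ such that for every $G$, every pair $(M,M')$ and every $h\in\cI_\sr(G)$,
\[\Theta_M^G(h)^{M'}=\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')\,\Theta_{M'}^{G',\st}(h^{G'}).\]
\end{theorem}

Evaluation on stable tempered virtual characters gives Theorem \ref{A}.

\begin{proof}
We argue by induction on $G$, and prove at the same time that for quasi-split $H$
\begin{equation}\label{eq:invst}
\Theta_H^{H,\st}(h')=h',\qquad(\mathbf S\Theta^{H,\st}(h'))_R=0\quad(R\neq H).
\end{equation}
These equations determine $\Theta^{H,\st}$, which is therefore compatible with isomorphisms.

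Put $k=\Theta^G(h)$, and $k[G']=\Theta^{G',\st}(h^{G'})$ for lower $G'$. The averaging of \S\ref{subsec:endo} does not change these families. If $G$ is quasi-split, let $k[G]$ be the unique family that makes the defects $d_{M'}(k,k[\cdot])$ vanish at the principal pairs.

We show by induction on $\deg M$ that the defect also vanishes at a non-principal pair $(M,M')$. This is clear for $M=G$. For $M\ne G$, only lower data occur in $\cE_{M'}(G)$, and $M'$ is a proper Levi subgroup of each. So the left side of \eqref{eq:key} vanishes, by \eqref{eq:inv} and \eqref{eq:invst}. The right side reduces to $d_{M'}(k,k[\cdot])$, which is thus zero.

Finally, let $G$ be quasi-split and apply \eqref{eq:key} to a principal pair with $M\neq G$. The right side vanishes, and the left side is $-(\mathbf Sk[G])_M$. Also $k[G]_G=h^G$. So $k[G]$ satisfies \eqref{eq:invst} with $h'=h^G$. It therefore depends only on $h^G$, and defines $\Theta^{G,\st}(h^G)$.
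\end{proof}

\subsection{Local identity}

\begin{definition}[Transfer of a test function]\label{def:system}
The following notions are defined by induction on $G$.
\begin{enumerate}
\item A \emph{system} $\ff$ on $G$ consists of $f\in\mathcal C(G)$ and a system $\ff[G']$ on each lower $G'\in\cE(G)$. If $G$ is quasi-split we put $\ff[G]=\ff$.
\item Consider the identities
\begin{align}
J_M(f)^{M'}&=\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')\,J_{M'}^\st(\ff[G']),\label{eq:geom}\\
\phi_M(f)^{M'}&=\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')\,\phi_{M'}^\st(\ff[G']).\label{eq:spec}
\end{align}
If $G$ is quasi-split, the stable families $J^\st(\ff)$ and $\phi^\st(\ff)$ are defined by imposing them at the principal pairs.
\item The system is \emph{geometric} if \eqref{eq:geom} holds at every pair and the systems $\ff[G']$ on the lower data are geometric. It is \emph{spectral} if \eqref{eq:spec} holds at every pair and those systems are spectral.
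\end{enumerate}
\end{definition}

The first condition involves only weighted orbital integrals, and has the shape of the weighted fundamental lemma. The second, evaluated on stable tempered characters, involves only weighted characters. Both conditions are linear, and $\phi_M^\st(\ff)\in S\cI(M)$.

\begin{theorem}\label{thm:equiv}
A system $\ff$ is geometric if and only if it is spectral. If so, and if $G$ is quasi-split, then $J^\st(\ff)=\mathbf S\phi^\st(\ff)$.
\end{theorem}
\begin{proof}
We use induction on $G$. Under either hypothesis the lower systems are both geometric and spectral, and satisfy $J^\st=\mathbf S\phi^\st$. Apply Lemma \ref{lem:key} with $k=\phi(f)$ and $k[G']=\phi^\st(\ff[G'])$. Let $d^{\rm geom}$ and $d^{\rm spec}$ be the defects in \eqref{eq:geom} and \eqref{eq:spec}. At a non-principal pair we obtain
\begin{equation}\label{eq:defects}
d_{M'}^{\rm geom}=d_{M'}^{\rm spec}+\sum_{L\supsetneq M}\ \sum_{L'\in\cE_{M'}(L)}\iota_{M'}(L,L')\,S_{M'}^{L'}\,d_{L'}^{\rm spec}.
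\end{equation}
At principal pairs both defects vanish by definition. The equivalence follows by induction on $\deg M$.

Suppose now that $G$ is quasi-split and $\ff$ is spectral. At a principal pair the right side of \eqref{eq:key} vanishes. The vanishing of the left side says that $\mathbf S\phi^\st(\ff)$ satisfies the equation defining $J^\st(\ff)$.
\end{proof}

\section{A non-invariant trace Paley--Wiener theorem}\label{sec:PW}

\subsection{Statement and first reduction}
Let $\Sigma$ be a $W_0^G$-stable set of couples. A \emph{$\Sigma$-family} is a $W_0^G$-invariant collection $u=(u_L^Q)_{(L,Q)\in\Sigma}$ of class functions on the sets $L(F)\cap G_\sr$, subject to the following condition. For all $M\in\cL$ and $\gamma\in M(F)\cap G_\sr$, there is a $(G,M)$-family $c$ with
\[c_L^Q=u_L^Q(\gamma)\qquad\text{for all }(L,Q)\in\Sigma\text{ with }L\supseteq M.\]
Let $\cH_M^\Sigma$ be the quotient of the vector space $\cH_M$ defined by these coordinates. The condition says that $u$ defines a function $\mathbf u_M:M(F)\cap G_\sr\to\cH_M^\Sigma$. Every element of $L(F)\cap G_\sr$ is conjugate in $L(F)$ to an elliptic element of some $M\in\cL^L$. So $u$ is determined by the values of the $\mathbf u_M$ at elliptic elements.

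\begin{theorem}\label{thm:PW}
Assume that $(M,Q)\in\Sigma$ implies $(L,Q)\in\Sigma$ for all $L\in\cL^{M_Q}(M)$. A collection $u$ equals $(J_L^Q(f))_{(L,Q)\in\Sigma}$ for some $f\in C_c^\infty(G(F))$ if and only if
\begin{enumerate}
\item $u$ is a $\Sigma$-family of functions with bounded support;
\item there are $h_L^Q\in\cI(L)$ such that $u_M^Q=\sum_{L\in\cL^{M_Q}(M)}I_M^Lh_L^Q$ for all $(M,Q)\in\Sigma$.
\end{enumerate}
In that case $h_L^Q=\phi_L^Q(f)$.
\end{theorem}

\begin{remark}\label{rem:free}
If all couples in $\Sigma$ have $Q=G$, every $W_0^G$-invariant collection is a $\Sigma$-family, and we obtain Theorem \ref{C}. To see this, let $L\in\cL(M)$ and $R\in\cP(L)$, and let $x_R$ be the product of the $x_Q$ with $Q\supseteq R$. It has degree $\deg L$. Its restriction to $(a_L^G)^*$ is supported on the chamber of $R$, whence $(x_R)_L^G\ne0$. It vanishes on $(a_{L_1}^G)^*$ for every other $L_1$ of that degree. Hence $(x_R)_{L_1}^G=0$ for all $L_1\neq L$.
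\end{remark}

Let $\sF^k$ be the space of $f\in C_c^\infty(G(F))$ with $J_L^Q(f)=0$ for all couples of degree $<k$. By \eqref{eq:tri}, it is equivalent to ask that $\phi_L^Q(f)=0$ for these couples. For $f\in\sF^k$ and $(L,Q)$ of degree $k$, we then have
\begin{equation}\label{eq:lead}
J_L^Q(f)=\phi_L^Q(f)\in\cI_c(L)
\end{equation}
by \eqref{eq:tri} and Lemma \ref{lem:bounded}.

\begin{proposition}\label{prop:graded}
Let $\Sigma$ be a $W_0^G$-stable set of couples of degree $k$. Let $\sB$ be the space of $\Sigma$-families $b$ with $b_L^Q\in\cI_c(L)$, and let $\sA\subseteq\sB$ be the image of $\sF^k$ under $f\mapsto(J_L^Q(f))$. Then $\sA=\sB$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:PW}, given the proposition]
The conditions are linear, and they are necessary by \eqref{eq:tri}. Let $u$ satisfy them and vanish in degrees $<k$. Then $h$ vanishes in degrees $<k$. So in degree $k$ we have $u_L^Q=h_L^Q$, and this lies in $\cI_c(L)$ by Lemma \ref{lem:bounded}. By the proposition, we can subtract the weighted orbital integrals of an element of $\sF^k$ so that $u$ vanishes in degrees $\le k$. We conclude by iteration. The last assertion follows from \eqref{eq:tri}.
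\end{proof}

In the rest of this section $k$, $\Sigma$, $\sA$ and $\sB$ are as in the proposition. Let $\mathcal Z$ be the Bernstein centre of $G(F)$ if $F$ is $p$-adic, and the centre of the enveloping algebra if $F=\R$. It maps to its analogue for $L$ by $z\mapsto z_L$. It acts by scalars on representations induced from irreducible ones, so $\phi_L^Q(zf)=z_L\phi_L^Q(f)$. With \eqref{eq:lead}, this shows that
\begin{equation}\label{eq:module}
\sA\ \text{is a $\mathcal Z$-submodule of}\ \textstyle\bigoplus_{(L,Q)\in\Sigma}\cI_c(L).
\end{equation}

\subsection{Non-archimedean case}
Let $F$ be $p$-adic.

\begin{lemma}\label{lem:span}
The elements $v(x)$, $x\in G(F)$, span $\cH_M$.
\end{lemma}
\begin{proof}
Let $\mathcal Y^G$ be the vector space of $(G,M_0)$-orthogonal sets $Y=(Y_P)_{P\in\cP(M_0)}$. A system of linear coordinates on it is given by the projection $Y_G\in a_G$ and the numbers $t_Q=\varpi_Q(Y_P)$, where $Q$ is maximal and $P\subseteq Q$. Call a polynomial on $\mathcal Y^G$ \emph{admissible} if it has the form $\sum_Pp_P(Y_P)$.

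Let $\ell$ be a non-zero linear form on $\cH_M$. The polynomial
\[p(Y)=\ell\Bigl(\exp\Bigl(-\sum_{Q\supseteq M}t_Qx_Q\Bigr)\Bigr)\]
is non-zero, because the $x_Q$ generate $\cH_M$. It is admissible, because each $c_L^Q$ is a linear combination of derivatives at $0$ of the functions $c_P$. So it suffices to show that an admissible $p$ vanishing at $H(x)=(H_P(x))_P$ for all $x\in G(F)$ is zero.

\emph{Step 1.} Fix $P_0=M_0N_0$. For a standard maximal $Q$, let $\Delta_Q(x)$ be the determinant of $\mathrm{Ad}(x):\bar{\mathfrak n}_Q\to\g/\q=\bar{\mathfrak n}_Q$. It transforms by a character under $Q$ on the left and under $\bar Q$ on the right. It is non-zero at $\dot w$ exactly when $w\in W_0^{M_Q}$. Put $\Delta_{wQ}(x)=\Delta_Q(\dot w^{-1}x)$; its absolute value depends only on $wQ$.

Let $\Omega\subseteq G(F)$ be the dense open set where no $\Delta_Q$ vanishes. For $x\in\Omega$, let $\widehat H(x)\in\mathcal Y^G$ have coordinates $H_G(x)$ and $t_Q=-\log|\Delta_Q(x)|$. The map $\widehat H$ is locally constant. By the Bruhat decomposition, for each $w$ we can write $\dot w^{-1}x=nm\bar n\in N_0M_0\bar N_0$, and then $\widehat H_{wP_0}(x)=wH_{M_0}(m)$.

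For $a\in A_{M_0}(F)$, it follows that $\widehat H(xa)$ is an affine function of $H_{M_0}(a)$. It equals $H(xa)$ as soon as the elements $a^{-1}\bar na$ lie in $K$, which holds for $H_{M_0}(a)$ in a translate of a chamber. Hence $p(\widehat H(xa))=0$ for all $a$, and so $p\circ\widehat H=0$.

\emph{Step 2.} We show by induction on the rank that an admissible $p$ with $p\circ\widehat H=0$ is zero. It suffices to prove that $\partial p/\partial t_Q=0$ for each maximal $Q$, for then $p$ is a polynomial on $a_G$ vanishing on a lattice. By $W_0^G$-symmetry we may take $Q=LN_Q$ standard, attached to the simple root $\alpha$.

For $Q'\neq Q$, the function $\Delta_{Q'}$ is not identically zero on $Q\dot s_\alpha$. Otherwise it would vanish on the closure of $P_0\dot s_\alpha\bar P_0$, which contains every $\dot w$ with $w\notin W_0^L$ \cite[\S3]{BT}. Writing $Q'=w_1Q_1$ with $Q_1$ standard, we would get $w_1W_0^{M_{Q_1}}\subseteq W_0^L$, and so $Q'=Q$.

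Thus, for $l$ in a dense open subset of $L(F)$, there is $n\in N_Q(F)$ such that $\Delta_Q$ is the only one of the functions $\Delta_{Q'}$ vanishing at $z=nl\dot s_\alpha$. Let $x\in\Omega$ tend to $z$. The coordinate $t_Q$ of $\widehat H(x)$ tends to infinity, and the others are eventually constant. So $p$, and hence $\partial p/\partial t_Q$, vanishes on the line
\[Y_G=H_G(z),\qquad t_{Q'}=-\log|\Delta_{Q'}(z)|\quad(Q'\ne Q).\]

Suppose that $Q'\neq Q$ contains some $P\subseteq Q$. Then $Q'=w_1Q_1$ with $w_1\in W_0^L$ and $Q_1\ne Q$ standard. As $\dot s_\alpha\in K\cap M_{Q_1}$, we get $|\Delta_{Q'}(z)|=|\Delta_{Q'}(l)|$. So the point of the line with $t_Q=-\log|\Delta_Q(l)|$ satisfies $(Y_P)_{P\subseteq Q}=\widehat H^L(l)$, where $\widehat H^L$ is the analogue of $\widehat H$ for $L$. But $Y_P$ depends on $t_Q$ only when $P\subseteq Q$. So $\partial p/\partial t_Q$ is an admissible polynomial in $(Y_P)_{P\subseteq Q}\in\mathcal Y^L$. It is zero by induction.
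\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graded} for $p$-adic $F$]
Choose a non-zero invariant polynomial $\Delta$ on $G$, defined over $F$ and vanishing outside $G_\sr$. Let $\chi_j$ be the characteristic function of $\{|\Delta|\ge1/j\}$, and let $b\in\sB$.

We first show that $\chi_jb\in\sA$. Let $T$ be an elliptic maximal torus of some $M\in\cL$, with Weyl group $W_T$ in $G(F)$. On $T(F)$ write $\chi_j\mathbf b_M=\sum_ib_ie_i$, where $b_i\in C_c^\infty(T(F)\cap G_\sr)$ and the $e_i$ are lifted to $\cH_M^k$. By Lemma \ref{lem:span} there are $\beta_i\in C_c^\infty(T(F)\backslash G(F))$ with $\int\beta_i(x)v(x)\,dx=e_i$ in $\cH_M$. Put
\[f_T(y)=|W_T|^{-1}\sum_{(\gamma,x)\,:\,x^{-1}\gamma x=y}|D^G(\gamma)|^{-1/2}\sum_ib_i(\gamma)\beta_i(x),\]
where $\gamma\in T(F)\cap G_\sr$ and $x\in T(F)\backslash G(F)$. For $\gamma\in T(F)$, the element $\mathbf J_M(\gamma,f_T)$ is the $W_T$-average of $\sum_ib_ie_i$. It lies in $\cH_M^k$, and its image in $\cH_M^\Sigma$ is $\chi_j\mathbf b_M(\gamma)$ by the invariance of $b$. The sum of the $f_T$ over the conjugacy classes of maximal tori lies in $\sF^k$ and has image $\chi_jb$.

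Suppose that $b\notin\sA$. Let $e\in\mathcal Z$ be the idempotent of a finite union of Bernstein components such that $eb=b$. The algebra $e\mathcal Z$ is finitely generated. By \cite{BDK}, the Grothendieck group of the corresponding components of $L$ is spanned by finitely many families $\mathrm{Ind}_M^L(\tau\otimes\psi)$, where $\tau$ is irreducible and $\psi$ runs over the torus $X_M$ of unramified characters of $M(F)$. By Kazhdan's density theorem \cite{Ka}, their traces embed $e\bigoplus_\Sigma\cI_c(L)$ in a finite direct sum $\mathscr E$ of rings $\CC[X_M]$. This $\mathscr E$ is a finite $e\mathcal Z$-module.

By \eqref{eq:module} and Krull's intersection theorem, $b\notin e\sA+\mathfrak m^r\mathscr E$ for some maximal ideal $\mathfrak m$ and some $r$. Choose a linear form $\Lambda$ that kills this subspace and not $b$. It is a finite combination of derivatives in $\psi$ of the above traces. As such it extends to $\bigoplus_\Sigma\cI_c(L)$, where it factors through $e$ and so kills $\sA$.

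Characters are locally integrable, and a derivative in $\psi$ inserts a polynomial in $H_M$. So $\Lambda(b)$ is a finite sum of absolutely convergent integrals of the functions $b_L^Q$ over regular classes. By dominated convergence, $\Lambda(b)=\lim_j\Lambda(\chi_jb)=0$. This is a contradiction.
\end{proof}

\subsection{Archimedean case}
Let $F=\R$. In this subsection Lie algebras are complexified. Let $\mathbf T$ be a maximal torus of $G_\CC$, with Lie algebra $\mathfrak t$, Weyl group $W$ and coordinate ring $\cO$. Thus $\cO^W$ is the ring of invariant polynomials on $G_\CC$. Let $U$ be the enveloping algebra of $\g$, $U_+$ its augmentation ideal, and $U^{\mathbf T}$ the centralizer of $\mathbf T$.

Let $\cR=\bigoplus_k\cR^k$ be the ring of continuous piecewise polynomial functions on the fan of Weyl chambers in the real span of the roots. It has generators $x_\q$ as in \S\ref{subsec:GM}, indexed by the maximal parabolic subalgebras $\q\supseteq\mathfrak t$.

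An element $u\in U^{\mathbf T}$ acts on a highest weight vector of weight $\lambda$, relative to a Borel subalgebra $\mathfrak b\supseteq\mathfrak t$, by a scalar $\chi_{\mathfrak b}(u)(\lambda)$ that is polynomial in $\lambda$. This scalar is the same for all $\mathfrak b$ for which $\lambda$ is dominant. One sees this in the module induced from the character $\lambda$ of the parabolic subalgebra that $\lambda$ defines. We obtain a $W$-equivariant ring homomorphism $\chi:U^{\mathbf T}\to\cR$.

\begin{lemma}\label{lem:verma}
For every $c\in\cR^k$ there is $u\in U^{\mathbf T}$ with $\chi(u)\equiv c$ modulo terms of degree $>k$.
\end{lemma}
\begin{proof}
It suffices to treat the generators $x_\q$. Fix $\q$ and a Borel subalgebra between $\mathfrak t$ and $\q$. Let $\alpha$ be the simple root in the nilradical of $\q$, and choose root vectors with $\varpi_\q([e_\alpha,e_{-\alpha}])=1$. Let $v_z$ be the generator of the module induced from the character $z\varpi_\q$ of $\q$. For $u\in U$, let $\omega_z(u)$ be the coefficient of $v_z$ in $uv_z$, and let $\partial_\q(u)$ be its derivative at $z=0$. For $u\in U^{\mathbf T}\cap U_+$ we have
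\[\chi(u)\equiv\sum_\q\partial_\q(u)\,x_\q\quad\text{modulo terms of degree }>1.\]

Let $y\in U_+$, so that $\omega_0(y)=0$. For $X\in\bar\q$ we have $\omega_z(Xy)=z\varpi_\q(X)\omega_z(y)$. Also $e_\alpha e_{-\alpha}v_z=zv_z$. Therefore
\begin{equation}\label{eq:der}
\partial_\q(Xy)=0,\qquad\partial_\q(e_\alpha y)=\text{the coefficient of }e_{-\alpha}v_0\text{ in }yv_0.
\end{equation}
The module $U_+v_0$ is generated by $e_{-\alpha}v_0$, a highest weight vector of weight $-\alpha$. Let $V_\q$ be its simple quotient, and let the left ideal $\mathcal K_\q$ be the kernel of $U_+\to V_\q$. Since $\bar\q$ and $e_\alpha$ generate $\g$, we have $U_+=\bar\q U+e_\alpha U$. So \eqref{eq:der} gives $\partial_\q(U_+\mathcal K_\q)=0$.

The elements of $\g$ acting locally finitely on a finitely generated module form a subalgebra \cite{Fe}. For $V_\q$ this subalgebra contains $\q$. It does not contain $e_{-\alpha}$, as $\langle-\alpha,\alpha^\vee\rangle<0$. So it equals $\q$, and the $V_\q$ are pairwise non-isomorphic. Hence $U_+\to\bigoplus_{\q'}V_{\q'}$ is surjective.

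This map respects weights, for the adjoint action on $U_+$. Choose $y\in U_+$ of weight $-\alpha$ with image $e_{-\alpha}v_0$ in $V_\q$ and $0$ in the other $V_{\q'}$. Then $u=e_\alpha y$ lies in $U^{\mathbf T}\cap U_+$, and $\partial_{\q'}(u)=\delta_{\q,\q'}$.
\end{proof}

Let $T$ be an elliptic maximal torus of $M\in\cL$, and identify $T_\CC$ with $\mathbf T$ by conjugation. The fan of \S\ref{subsec:GM} is the trace on $(a_M^G)^*$ of the fan of Weyl chambers. So restriction gives a homomorphism
\[\rho:\cR\longrightarrow\cH_M.\]
It is surjective. Indeed, let $Q\in\cF(M)$ be maximal and choose a maximal $\q$ containing its Lie algebra. Two distinct maximal elements of $\cF(M)$ generate $G$, so $\q$ contains the Lie algebra of no other. Hence $x_\q$ restricts to a positive multiple of $x_Q$.

\begin{lemma}\label{lem:operator}
Let $c\in(\cO\otimes\cR^k)^W$. After multiplying $c$ by a non-zero element of $\cO^W$, there is a differential operator $D_c:C_c^\infty(G(\R))\to\sF^k$ with the following property. For all $(M,T)$ as above and $\gamma\in T(\R)\cap G_\sr$, the part of degree $k$ of $\mathbf J_M(\gamma,D_cg)$ is $\rho(c(\gamma))\,g_G(\gamma)$.
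\end{lemma}
\begin{proof}
By Lemma \ref{lem:verma} and averaging, there is $u\in(\cO\otimes U^{\mathbf T})^W$ with $\chi(u)\equiv c$ modulo terms of degree $>k$. Let $U$ act on functions on $G$ through the left regular representation. Then $U^{\mathbf T}$ acts by algebraic differential operators on $\mathbf T\backslash G_\CC$.

Take the transpose of $u(\gamma)$ for an invariant volume form. This gives a $W$-invariant operator on $(\mathbf T\cap G_\sr)\times\mathbf T\backslash G_\CC$ that differentiates only in the second variable. It descends to $G_{\sr,\CC}$ along the \'etale $W$-cover $(\gamma,x)\mapsto x^{-1}\gamma x$. Multiply $u$ and $c$ by a high power of a non-zero invariant polynomial vanishing outside $G_\sr$. The operator then extends to an algebraic differential operator $D_c$ on $G_\CC$, which acts on $C_c^\infty(G(\R))$.

For the left regular representation, $x\mapsto e^{-\lambda(H_P(x))}$ is a highest weight vector of weight $\lambda$, relative to every Borel subalgebra between $\mathfrak t$ and $\mathfrak p$. Expanding in $\lambda$, we get $u(\gamma)v=\rho\chi(u(\gamma))\cdot v$. Integration by parts on $T(\R)\backslash G(\R)$ gives
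\[\mathbf J_M(\gamma,D_cg)=\rho\chi(u(\gamma))\cdot\mathbf J_M(\gamma,g).\]
The first factor has no term of degree $<k$, and its term of degree $k$ is $\rho(c(\gamma))$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:torsion}
Some non-zero element of $\cO^W$ maps $\sB$ into $\sA$.
\end{lemma}
\begin{proof}
Both spaces are stable under multiplication by $\cO^W$. Since $W$ acts faithfully on $\mathbf T$, Galois descent gives a basis $(c_j)$ of $\mathrm{Frac}(\cO)\otimes\cR^k$ contained in $(\cO\otimes\cR^k)^W$. We may assume that the operators $D_{c_j}$ exist. Clearing denominators in the dual basis, we find $c_j^*\in(\cO\otimes(\cR^k)^*)^W$ and $0\ne\delta\in\cO^W$ with
\[\sum_jc_j\,\langle c_j^*,\cdot\rangle=\delta\cdot\mathrm{id}.\]
Let $\sB_r$ consist of the $b\in\sB$ with $\mathbf b_M=0$ whenever $\deg M>r$. Then $\sB_{-1}=0$ and $\sB_{\deg M_0}=\sB$. So it suffices to show that $\delta\sB_r\subseteq\sA+\sB_{r-1}$.

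Let $b\in\sB_r$ and $\deg M=r$. The coordinates of $\mathbf b_M$ lie in $\cI_c(M)$ and are cuspidal, that is, they vanish at non-elliptic elements. Suppose that $M$ has an elliptic maximal torus $T$; it is unique up to conjugacy. Let $W_T\subseteq W$ be its Weyl group in $G(\R)$, and $W^M\subseteq W$ the complex Weyl group of $M$. The surjection $\cR^k\to\cH_M^\Sigma$ induced by $\rho$ is equivariant under $W^MW_T$, with $W^M$ acting trivially on the target. Choose an equivariant linear section $\sigma$, and put
\[u_j=\langle c_j^*,\sigma\mathbf b_M\rangle\qquad\text{on }T(\R)\cap G_\sr.\]
This is a combination of the coordinates of $\mathbf b_M$ with coefficients in $\cO^{W^M}$, which are invariant polynomials on $M$. So it defines a cuspidal element of $\cI_c(M)$. It is $W_T$-invariant, hence invariant under the normalizer of $M$.

Such an element extends to $G$, by \cite{Bo} (see also \cite[I.4.3]{MW}). Precisely, there is $g_j\in C_c^\infty(G(\R))$ such that $(g_j)_G$ equals $u_j$ on $M$ and vanishes on every Levi subgroup of degree $\geq r$ not conjugate to $M$. By Lemma \ref{lem:operator}, the image of $\sum_jD_{c_j}g_j$ in $\sA$ vanishes on those Levi subgroups too. On $T$ it equals $\sum_j\rho(c_j)u_j=\delta\mathbf b_M$. Summing over the conjugacy classes of $M$ completes the proof.
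\end{proof}

The next lemma is the analogue for a torus of \cite[Theorem 5]{LS}, and the proof is adapted from there.

\begin{lemma}\label{lem:simple}
The ring $A=\mathcal D(\mathbf T)^W$ of invariant algebraic differential operators is simple. It is generated by $\cO^W$ and $\mathrm{Sym}(\mathfrak t)^W$.
\end{lemma}
\begin{proof}
The ring $\mathcal D(\mathbf T)$ is simple. Its units are functions, so $W$ acts by outer automorphisms. Hence $A$ is simple \cite[Chapter 2]{Mo}.

Let $B$ be the subring generated by $\cO^W$ and $\mathrm{Sym}(\mathfrak t)^W$. The graded ring $\cO\otimes\mathrm{Sym}(\mathfrak t)$ of $\mathcal D(\mathbf T)$ is finite over $\cO^W\otimes\mathrm{Sym}(\mathfrak t)^W$. So $\mathcal D(\mathbf T)$ and its direct summand $A$ are finitely generated $B$-modules on each side.

Put $E=\mathrm{Frac}(\cO^W)$. Commutators with functions are locally nilpotent, so $EB=BE$ is a ring. Taking commutators with a non-degenerate invariant Laplacian shows that it contains the gradients of the elements of $\cO^W$. These span the derivations of $E$, so $EB\supseteq A$. By finite generation there is $0\ne\delta\in\cO^W$ with $\delta A\subseteq B$ and $A\delta\subseteq B$. Then $A=A\delta^2A\subseteq B$.
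\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graded} for $F=\R$]
The ring $A$ acts on smooth $\Sigma$-families, one maximal torus at a time. By Harish-Chandra's differential equations, $\mathcal Z\simeq\mathrm{Sym}(\mathfrak t)^W$ acts on $\cI_c(L)$ through this action. So $\sB$ is stable under $\cO^W$ and $\mathrm{Sym}(\mathfrak t)^W$, and so is $\sA$ by \eqref{eq:module}. By Lemma \ref{lem:simple}, $\sB/\sA$ is a module over the simple ring $A$. Its annihilator is non-zero by Lemma \ref{lem:torsion}. Hence $\sB/\sA=0$.
\end{proof}

\section{Existence of the non-invariant transfer}\label{sec:exist}

A system is \emph{compactly supported} if all its functions are.

\begin{theorem}\label{thm:exist}
Every $f\in C_c^\infty(G(F))$ extends to a compactly supported system that is geometric and spectral.
\end{theorem}

\begin{lemma}\label{lem:nonempty}
For every pair, the number $\nu(M')=\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')$ is positive.
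\end{lemma}
\begin{proof}
We must show that $\cE_{M'}(G)$ is not empty. Put $\widehat A=Z(\widehat M)^{\Gamma,0}=Z(\widehat M')^{\Gamma,0}$, and take a maximal torus of $\widehat M'$; it contains $s_M$. Choose roots $\beta_i$ of this torus in $\widehat G$ whose restrictions form a rational basis of the characters of $\widehat A/Z(\widehat G)^{\Gamma,0}$. There is $s\in s_M\widehat A$ with $\beta_i(s)=1$ for all $i$. Then $Z(\widehat G'(s))^{\Gamma,0}$ lies in $\widehat A$ and is killed by the $\beta_i$. So $G'(s)$ is elliptic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
By Theorem \ref{thm:equiv} it suffices to find a spectral system. We prove the following by induction on $G$.

\smallskip\noindent
$(*)$ \emph{Suppose that $\phi_M(f)=0$ for $\deg M<k$, where $k\ge0$. Then $f$ extends to a compactly supported spectral system $\ff$. If $G$ is quasi-split, we may also require that $\phi_M^\st(\ff)=\phi_M(f)^M$ for $\deg M\le k$.}

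\smallskip
For a quasi-split group $H$, the statement $(*)$ has the following consequence.

\smallskip\noindent
$(**)$ \emph{Let $(e_R)_{\deg R=j}$ be a $W_0^H$-invariant collection with $e_R\in S\cI_c(R)$. There is a compactly supported spectral system on $H$ whose family $\phi^\st$ vanishes in degrees $<j$ and equals $e$ in degree $j$.}

\smallskip\noindent
Indeed, lift $e$ to a $W_0^H$-invariant collection in the spaces $\cI_c(R)$. Realize it by Proposition \ref{prop:graded} and Remark \ref{rem:free}, and apply $(*)$. If $H$ carries a central character, lift $e$ to functions without central character and integrate the resulting function over the central torus.

We now prove $(*)$ for $G$, so $(**)$ is available for the lower data. Start with $\ff[G']=0$ for all lower $G'$. We modify these systems for $j=0,1,\dots,\deg M_0$ in turn, keeping them spectral and compactly supported.

Suppose that $d^{\rm spec}$ vanishes at all pairs of degree $<j$, and let $(M,M')$ be non-principal of degree $j$. By \eqref{eq:defects}, $d_{M'}^{\rm spec}=d_{M'}^{\rm geom}$. The left side lies in $S\cI(M')$, and the right side has bounded support. So $d_{M'}^{\rm spec}\in S\cI_c(M')$ by Lemma \ref{lem:bounded}.

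Let $G'\in\cE(G)$ be lower, and let $R$ be a Levi subgroup of $G'$ of degree $j$. Suppose that $(G',R)$ is isomorphic to $(G'',M')$, for some non-principal pair $(M,M')$ and some $G''\in\cE_{M'}(G)$. Then let $e[G']_R$ be the transport of $\nu(M')^{-1}d_{M'}^{\rm spec}$. Otherwise put $e[G']_R=0$. By the end of \S\ref{subsec:endo}, this is independent of the choices. It is therefore invariant under $W_0^{G'}$ and under the automorphisms of the datum.

Add to each $\ff[G']$ the system that $(**)$ attaches to $e[G']$. The spectral defects in degrees $<j$ do not change. At a non-principal pair of degree $j$, the defect decreases by
\[\sum_{G'\in\cE_{M'}(G)}\iota_{M'}(G,G')\,\nu(M')^{-1}d_{M'}^{\rm spec}=d_{M'}^{\rm spec},\]
and so becomes zero. After the last step the system is spectral.

For $j<k$ the defects are already zero, and we add nothing. For $j=k$ the added families $\phi^\st$ vanish at the Levi subgroups of degree $k$ that come from principal pairs. Later steps do not affect degrees $\le k$. So the lower data contribute nothing to \eqref{eq:spec} at the principal pairs of degree $\le k$. This is the last assertion of $(*)$.
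\end{proof}

\section{Inner forms of the general linear group}\label{sec:GL}

Let $D$ be a central division algebra of degree $d$ over $F$. Put $G=\GL_{m,D}$ and $G^*=\GL_n$, with $n=md$. A Levi subgroup of $G^*$ \emph{transfers} if its block sizes are divisible by $d$, and a parabolic subgroup transfers if its Levi factor does. For $f\in\mathcal S(\g(F))$ put $f_s=f\,|\mathrm{Nrd}|^{s+(n-1)/2}$. This lies in $\mathcal C(G)$ when $\mathrm{Re}(s)>0$ \cite[\S4.3]{Lu2}.

We recall the definitions of \cite[\S6.4]{Lu2}, which make sense for any $F$. A function $f^*\in\mathcal S(\g^*(F))$ is a \emph{geometric transfer} of $f$ if, on regular semisimple elements of the Lie algebras,
\[J_{L^*}^{Q^*}(X^*,f^*)=J_L^Q(X,f),\qquad J_{L'}^{Q'}(\cdot,f^*)=0\ \text{ if $Q'$ does not transfer}.\]
It is a \emph{spectral transfer} of $f$ if, on tempered representations and for $\mathrm{Re}(s)>0$,
\[J_{L^*}^{Q^*}(\pi^*,f_s^*)=e(G)J_L^Q(\pi,f_s),\qquad J_{L'}^{Q'}(\cdot,f_s^*)=0\ \text{ if $Q'$ does not transfer}.\]
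Here $\pi\mapsto\pi^*$ is the Jacquet--Langlands correspondence and $e(G)=(-1)^{m(d-1)}$.

The weighted characters of \cite{Lu2} are defined with normalizing factors. The canonical ones are obtained from them by a unitriangular substitution whose coefficients depend only on those factors \cite[\S2]{A98}. By construction the factors are the same for $\pi$ and $\pi^*$ \cite[\S5.4]{Lu2}. So both normalizations give the same notion of spectral transfer.

\begin{theorem}\label{thm:GL}
Let $F$ be any local field of characteristic $0$.
\begin{enumerate}
\item A function $f^*$ is a geometric transfer of $f$ if and only if it is a spectral transfer of $f$. It suffices to check the spectral condition for one value of $s$.
\item Every $f\in\mathcal S(\g(F))$ has a transfer in $\mathcal S(\g^*(F))$. If $f$ has compact support in $\g(F)$, or in $G(F)$, the transfer can be chosen likewise.
\end{enumerate}
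\end{theorem}
\begin{proof}
(1) The only elliptic endoscopic datum of a Levi subgroup $L$ of $G$ is $L^*$. The transfer $u\mapsto u^*$ extends class functions by zero. For $h\in\cI(L)$ we have $h^*(\pi^*)=e(G)h(\pi)$, and $h^*$ vanishes at the other tempered representations. Theorem \ref{thm:stab} reads $(I_M^Lh)^*=I_{M^*}^{L^*}h^*$. In this case it is due to Arthur and Clozel \cite[Chapter 2, Theorem A]{AC}.

Let $\Sigma$ be the set of couples $(L',Q')$ of $G^*$ such that $L'$ transfers or $Q'$ does not. It satisfies the hypothesis of Theorem \ref{thm:PW}. Given $g\in\mathcal C(G)$, define $W_0^{G^*}$-invariant collections $u$ and $h$ on $\Sigma$ by
\[u_{L^*}^{Q^*}=J_L^Q(g)^*,\qquad h_{L^*}^{Q^*}=\phi_L^Q(g)^*,\]
and by $0$ when $Q'$ does not transfer. By \eqref{eq:tri} and the Arthur--Clozel identity, $u$ and $h$ satisfy condition (2) of Theorem \ref{thm:PW}. So for $g^*\in\mathcal C(G^*)$, unitriangularity gives
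\begin{equation}\label{eq:GLequiv}
\bigl(J_{L'}^{Q'}(g^*)\bigr)_\Sigma=u\iff\bigl(\phi_{L'}^{Q'}(g^*)\bigr)_\Sigma=h.
\end{equation}

These conditions contain one requirement absent from the definitions above: vanishing at the classes, or tempered representations, of $L^*$ that do not come from $L$. This requirement follows from the others. Such an object is induced from a Levi subgroup $M'$ that does not transfer. The descent formula expresses $J_{L^*}^{Q^*}$ through the $J_{M'}^{Q_1'}$ with $d_{M'}^{M_{Q^*}}(L^*,M_{Q_1'})\neq0$. None of these $Q_1'$ transfers, by \cite[Corollary 4.13]{Lu1}, a statement about block sizes alone.

Now take $g=f_s$ and $g^*=f_s^*$. At an invertible element, the weighted orbital integrals of $f$ and $f_s$ differ by a non-zero factor that depends only on the characteristic polynomial. Invertible elements are dense among the regular semisimple ones, where these integrals are continuous. So \eqref{eq:GLequiv} proves (1).

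(2) Let $g\in C_c^\infty(G(F))$. Then $u$ has bounded support, and it is a $\Sigma$-family. Indeed, let $\gamma'\in M'(F)$ be regular. If it comes from $G$, then it comes from an element $\gamma$ of a Levi subgroup $M$ corresponding to $M'$, and we use $\mathbf J_M(\gamma,g)$. Otherwise all the numbers $u_{L'}^{Q'}(\gamma')$ are zero. Theorem \ref{thm:PW} gives a transfer in $C_c^\infty(G^*(F))$.

Geometric transfer commutes with translation by scalars and with dilations. Any compact subset of $\g(F)$ has a scalar translate inside $G(F)$. So every $f\in C_c^\infty(\g(F))$ has a transfer in $C_c^\infty(\g^*(F))$.

It remains to treat Schwartz functions for archimedean $F$. Let $E$ be the Fr\'echet space of smooth functions supported in the unit ball of $\g(F)$. Let $E_r$ be the Fr\'echet space of all $(g,g^*)$, where $g\in E$ and $g^*$ is a transfer of $g$ supported in the ball of radius $r$. The images of the $E_r$, $r\in\mathbb N$, cover $E$. By the Baire and open mapping theorems, some $E_r\to E$ is surjective and open. Let $(q_i)$ be increasing seminorms defining the topology of $E_r$, and let $p_i$ be the quotient seminorms. They are continuous on $E$.

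A dyadic partition of unity gives $f=\sum_{j\ge0}g_j(2^{-j}\,\cdot)$, where $g_j\in E$ and $p_i(g_j)=O(2^{-Nj})$ for all $i$ and $N$. Choose $i(j)\to\infty$ so slowly that $p_{i(j)}(g_j)<2^{-j\,i(j)}$ for large $j$. Choose lifts $(g_j,g_j^*)\in E_r$ satisfying the same bound for $q_{i(j)}$. Then $f^*=\sum_jg_j^*(2^{-j}\,\cdot)$ converges in $\mathcal S(\g^*(F))$. Weighted orbital integrals are tempered, so $f^*$ is a transfer of $f$.
\end{proof}

\end{document}
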